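# Certifying Topological Order at All Scales by Local Error Correction at One Scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** Locally error-corrected decoration (LED) detects topological order by measuring stabilizers after a local decoder has acted. A violation probability $\epsilon$ is known to certify order up to lengths of about $\epsilon^{-1/2}$. We show that for gapped ground states, a test at one scale certifies order at all scales. Consider any finite-range Hamiltonian whose gap is $\gamma$ times its local strength. If each toric code stabilizer is violated with probability at most a constant times $\gamma/\log^2(1/\gamma)$, then a fixed decoder of range $D$ lowers this probability to $\exp(-D^{1/5})$ for all large $D$. The toric code can then be distilled locally, and preparing any large region takes depth proportional to its diameter. No closeness to a solvable Hamiltonian is assumed, and local incoherent noise is allowed. A family of trivial states shows that the threshold is optimal up to logarithms.

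---

Topological order is a property of arbitrarily long distances, whereas measurements have finite range and precision. The LED method of Cong *et al.* [1] addresses this mismatch by removing short-range fluctuations with a local decoder and then measuring the stabilizers of the toric code [2]. Their witness theorem states that a violation probability $\epsilon$ excludes preparation by circuits of depth below about $\epsilon^{-1/2}$, less the depth of the decoder. Tikku and Kim independently obtained a closely related bound [3]. Each increase in the certified length therefore requires a more precise experiment.

Results valid at all scales assume that the origin of the state is known. The Hamiltonian is a weak perturbation of a solvable one [4], or the state is obtained from a code state by weak noise [5–8]. Decodability has also been proposed as the definition of an emergent 1-form symmetry [9]. These results do not say whether decoding will keep improving for a given state of a strongly interacting system.

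Here we show that a spectral gap settles this question. Once the measured violation probability is below a threshold set by the gap, further decoding provably drives it to zero. LED thus becomes a finite-size criterion for topological order in the thermodynamic limit.

## Single-Scale Criterion

Suppose that an LED circuit outputs code qubits on a lattice of spacing $d$. Let $\Delta$ be the gap and $J$ the strength of the Hamiltonian per $d\times d$ cell, and write $\gamma=\Delta/J$. The criterion is that every output stabilizer is violated with probability at most $c_0\gamma/\log^2(1/\gamma)$. This precision does not depend on the length to be certified.

The criterion works because a local Hamiltonian can create anyons only in nearby pairs. In a dilute gas of unpaired anyons, the charge inside a large region would fluctuate strongly but change slowly, which a gap forbids. We make this precise through a Poincaré inequality for the syndrome distribution. Such consequences of a gap were studied in Refs. [10,11], and other constraints that a gap places on loop operators were found in Ref. [12].

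The new step is to apply this inequality to the *slack* of a syndrome, which measures how close matching in a window comes to failing. Small slack in neighboring windows implies small slack in a window twice as large, and the gap then reduces the probability of exceptions. After logarithmically many doublings, matching fails so rarely that a second iteration converges.

The conclusions are Theorems 1 and 2 in Methods. The criterion is also necessary: every gapped state from which the toric code can be distilled with rapidly decreasing error passes it at some finite scale (Corollary 3).

## Effect of Incoherent Errors

Apply any finite-depth circuit of local channels to a gapped ground state. Dilate it to a unitary circuit $V$ with ancillas in $|0\rangle$. The purified state is a ground state of

$$V\Big(H+\Delta\sum_a\big(1-|0\rangle\langle 0|_a\big)\Big)V^\dagger ,$$

which has finite range and gap at least $\Delta$. Our theorems therefore apply to the noisy state, and the decoder never acts on the environment. The noise need not be of Pauli type or known in detail. Only its range enters the constants.

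## The Gap of Trivial States

Read in reverse, the criterion bounds the gap of a trivial state whose violation probabilities are at most $\epsilon\le 1/2$:

$$\gamma\le C\epsilon\log^2(1/\epsilon).$$

Trivial states can thus imitate the toric code locally only by closing their gap. This resembles the bound on the gap of a Chern insulator in terms of its electron density [13], but it needs no conserved particle number.

Theorem 4 gives trivial states with $\gamma\ge c\epsilon/\log(1/\epsilon)$. Hence the gap assumption cannot be dropped, and the threshold can be improved by at most a factor of order $\log^3(1/\gamma)$.

## Outlook

The gap is a promise and is not itself verified by the test. Our constants are far from optimized, and we make no claim about existing experiments. We expect that the exponent $1/5$ can be improved. The proof uses the $\mathbb Z_2$ fusion rule, and an extension to non-abelian anyons remains open.

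## Methods

### Gapped States and Frames

We work on the infinite plane. A state $\omega$ has *gap* $\Delta$ for $H$ if every local operator $O$ satisfies

$$\omega\big(O^\dagger[H,O]\big)\ge\Delta\big(\omega(O^\dagger O)-|\omega(O)|^2\big).\tag{1}$$

This is the usual definition in infinite volume. It also holds for the unique gapped ground state of a finite system. Our proofs are local, so they apply in the bulk of such a system as well.

Lengths are measured in units of the code lattice spacing, using the maximum norm. The box $\Lambda_L(v)$ consists of the vertices within distance $L$ of $v$ and the edges joining them. Its *rim* is the set of vertices at distance exactly $L$, and the other vertices form its *interior*.

A *frame of range $R$* is a family of operators $X_e,Z_e$, indexed by the edges of $\mathbb Z^2$, that obey the Pauli algebra and act within distance $R$ of $e$. We require that $H=\sum_{x\in\mathbb Z^2}h_x$ with $\|h_x\|\le J$, and that $h_x$ commutes with $X_e,Z_e$ unless $e\in\Lambda_R(x)$. The system may contain any other degrees of freedom.

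The output qubits of an LED circuit, taken in the Heisenberg picture, form a frame. So do the bare qubits of a toric code lattice. We put

$$\gamma=\min\{\Delta/J,\,1/2\},\qquad A_v=\prod_{e\ni v}X_e,\qquad B_p=\prod_{e\in p}Z_e .$$

Constants $c,C>0$ depend only on $R$ unless stated otherwise, and may change from line to line.

Let $s_v=(1-A_v)/2$ be the syndrome and $\mu$ its distribution in $\omega$. Plaquettes are treated identically on the dual lattice. Edge sets are added modulo two, and $\partial E$ is the set of vertices of odd degree in $E$. A *move at $x$* is a map $s\mapsto s+\partial F$, where $F$ is a set of edges of $\Lambda_R(x)$.

### Details on the Decoder

A *decoder of range $D$* assigns to $s$ an edge set $K(s)$. Whether $e\in K(s)$ may depend only on $s$ within distance $D$ of $e$. The *residual syndrome* is $s+\partial K(s)$. We compose two kinds of layers.

**Cleaning layer.** Join two anyons if their distance is at most $2R$. Erase every connected component of even size and diameter at most $2R$, by a fixed rule using edges in its bounding box. Call the result $s^\flat$.

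**Matching layer of radius $L$.** An *explanation* of $s$ in a box $\Lambda$ is a set $E$ of edges of $\Lambda$ with $\partial E=s$ on the interior. Order edge sets by size. Among sets of equal size, prefer the one omitting the lexicographically first edge on which they differ. The layer selects an edge if it belongs to the least explanation in the box of radius $L$ centered at the edge's left or lower endpoint.

The second layer is a variant of the windowed matching decoders of Refs. [1,5]. Both layers are classical post-processing of the measured syndrome.

### Topological Order Witness

**Theorem 1.** *For each $R$ there are $c_0,C_0>0$ with the following property. Let $\omega$ satisfy (1), and suppose that in a frame of range $R$,*

$$\omega\Big(\frac{1-A_v}{2}\Big),\ \omega\Big(\frac{1-B_p}{2}\Big)\le \frac{c_0\gamma}{\log^2(1/\gamma)}\qquad\text{for all }v,p.\tag{2}$$

*Then for every $D\ge\gamma^{-C_0}$ there is a decoder of range $D$ that leaves an anyon at any given vertex or plaquette with probability at most $e^{-D^{1/5}}$. It has $O(\log\log D)$ layers and depends only on $R,\gamma,D$.*

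In particular, a corrected Wilson loop enclosing area $\mathcal A$ has expectation at least $1-2\mathcal A e^{-D^{1/5}}$.

Let $\rho$ be the restriction of $\omega$ to any subsystem on which the frame acts, such as the system without its environment. A circuit has *light cone* $t$ if it enlarges supports by at most distance $t$.

**Theorem 2.** *Assume (1) and (2). Let $D\ge\gamma^{-C_0}$, let $Q$ be any square of side $\ell$, and put $\delta=C\ell^2e^{-D^{1/5}}$.*

*(a) A circuit with ancillas and light cone $O(D)$ brings the code qubits in $Q$ within trace distance $\sqrt\delta$ of the toric code.*

*(b) Let $\rho'$ be any mixture of states prepared from product states, with ancillas, by circuits of light cone $t$. Then*

$$\tfrac12\|\rho_Q-\rho'_Q\|_1\ge 1-\delta-(15/16)^{\lfloor c\ell/(t+D)\rfloor^2}.$$

Taking $D$ of order $\log^5\ell$ shows that $\rho_Q$ cannot be approximated with light cone $o(\ell)$. This excludes finite-depth preparation. By the standard truncation of quasi-adiabatic continuation [14], it also excludes a gapped path to a product state. For any such trivial state, (2) must fail, which gives the gap bound in the main text.

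For the next statement, lengths are microscopic. Let $\epsilon_*(r)$ be the infimum of the largest violation probability over frames that have spacing at most $r$ and act within distance $r$ of their edges. Product ancillas are allowed.

**Corollary 3.** *Let $\omega$ be a gapped ground state of a finite-range Hamiltonian with uniformly bounded terms. Then, for some $c>0$ depending on $\omega$ and $H$, exactly one of the following holds:*

1. *$\epsilon_*(r)\ge c\,r^{-4}\log^{-2}r$ for all large $r$;*
2. *$\epsilon_*(r)\le\exp(-cr^{1/5})$ for all large $r$.*

*The second case occurs if and only if some frame satisfies (2).*

**Theorem 4.** *There is a smooth family of Hamiltonians $H_\epsilon$, $0<\epsilon\le1/2$, with $R,J=O(1)$, whose ground states $\omega_\epsilon$ have the following properties.*

*(a) All $B_p$ equal $1$, and the $s_v$ are independent with mean $\epsilon$.*

*(b) The gap is at least $c\epsilon/\log(1/\epsilon)$, and $\omega_{1/2}$ is a product state. Thus every $\omega_\epsilon$ is in the trivial phase.*

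*(c) Every decoder of range $D\ge\epsilon^{-1/2}$ leaves an anyon at some vertex with probability at least $c/D^2$.*

Theorem 1 rests on three lemmas. In the first, syndromes are restricted to a finite set containing every vertex under consideration, and we write

$$\nu_F(S)=\sum_{s\in S}\sqrt{\mu(s)\,\mu(s+\partial F)} .$$

**Lemma 5.** *Assume (1). Let $\Phi(s)$ be a local real function that changes by at most $\lambda$ under any move, and suppose $\Pr(\Phi\le a)\ge1/2$. For $u\ge a$ and $\tau>0$, let $S_{x,F}$ be the set of $s$ for which $\Phi(s)$ and $\Phi(s+\partial F)$ are distinct and both lie in $(u-\lambda,u+\tau+\lambda)$. Then*

$$\Pr(\Phi\ge u+\tau)\le\frac{\lambda^2}{\gamma\tau^2}\sum_{x,F}\nu_F(S_{x,F}).$$

The other two lemmas are deterministic. Put $\mathrm{cost}_E(Y)=|E+Y|-|E|$, which is additive over disjoint edge sets $Y$. Let $\mathrm{span}(\pi)$ be the distance between the ends of a path $\pi$. For $0\le\theta\le1$, define the *slack*

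$$\sigma^\theta_\Lambda(s)=\min_E\ \max_\pi\ \big[\theta\,\mathrm{span}(\pi)-\mathrm{cost}_E(\pi)\big].$$

Here $E$ runs over explanations in $\Lambda$, and $\pi$ over self-avoiding paths in $\Lambda$, including those of length zero.

Let $W_\Lambda(s)$ be the size of the least explanation. Adding the boundary of one edge to $s$ changes $W_\Lambda$ by at most $1$ and $\sigma^\theta_\Lambda$ by at most $2$. Since $\mathrm{cost}_E(\pi)\ge|\pi|-2|E|$, we also have $\sigma^\theta_\Lambda\le2W_\Lambda$.

**Lemma 6.** *Let $L$ be a multiple of $4$, $\kappa\le1/16$ and $\theta\ge1/2$. Suppose $\sigma^\theta_{\Lambda_L(z)}(s)\le\kappa L$ for the $81$ points $z\in v+\frac L2\mathbb Z^2$ within distance $2L$ of $v$. Then $\sigma^{\theta-4\kappa}_{\Lambda_{2L}(v)}(s)\le\kappa L$.*

**Lemma 7.** *Let $L\ge4$. Suppose $\sigma^{1/2}_{\Lambda_L(z)}(s)\le L/8$ for $z=v,\ v-(1,0),\ v-(0,1)$. Then the matching layer of radius $L$ leaves no anyon at $v$.*

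## Supplementary Information

### Proof of Lemma 5

Write $h_x=\sum_Fh_{x,F}$, where $h_{x,F}$ anticommutes with $X_e$ for $e\in F$ and commutes with all other $X_e$. Each component is a signed average of unitary conjugates of $h_x$, so its norm is at most $J$. If $P_s$ projects onto syndrome $s$, then $h_{x,F}P_s=P_{s+\partial F}h_{x,F}$.

For a real function $f(s)$, the real part of $\omega(f[H,f])$ is $\frac12\omega([f,[H,f]])$. Moreover,

$$[f,[h_{x,F},f]]=-\sum_s\big(f(s+\partial F)-f(s)\big)^2P_{s+\partial F}\,h_{x,F}\,P_s .$$

Equation (1) and the Cauchy–Schwarz inequality give

$$\mathrm{Var}(f)\le\frac1{2\gamma}\sum_{x,F}\sum_s\big(f(s+\partial F)-f(s)\big)^2\sqrt{\mu(s)\,\mu(s+\partial F)} .$$

Take $f=\min\{(\Phi-u)_+,\tau\}$. It vanishes with probability at least $1/2$, so $\mathrm{Var}(f)\ge\frac12\tau^2\Pr(\Phi\ge u+\tau)$. Only $s\in S_{x,F}$ contribute on the right, and for these $f$ changes by at most $\lambda$. ∎

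We will use two further facts. First, $S_{x,F}$ is invariant under the move, so Cauchy–Schwarz gives $\nu_F(S_{x,F})\le\mu(S_{x,F})$. Second, we iterate tail bounds as in Gromov and Milman [15]. For $G(u)=\Pr(\Phi>u)$ and $\tau\ge\lambda$, induction on $n$ shows that

$$G(u+\tau)\le\tfrac12G(u-\lambda)+b\ \ \text{for } a\le u\le a+2n\tau\quad\Longrightarrow\quad G(a+2n\tau)\le2^{-n}+2b.\tag{3}$$

### Proof of Lemmas 6 and 7

Call an explanation *reduced* if it cannot be lowered, in our order, by adding an edge set $Y$ in the box with $\partial Y=0$.

**The slack is attained by a reduced explanation.** Let $E$ attain the slack, and let $E'=E+Y$ be least among the sets obtained from it in this way. For a path $\pi$, the set $\pi+Y$ is the disjoint union of a path $\pi'$ with the same ends and a set $Y'$ with $\partial Y'=0$. Therefore

$$\mathrm{cost}_{E'}(\pi)=\mathrm{cost}_E(\pi')+\mathrm{cost}_E(Y')-\mathrm{cost}_E(Y)\ge\mathrm{cost}_E(\pi').$$

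So $E'$ also attains the slack.

**Overlapping explanations agree.** Let $E,E'$ be reduced explanations in two boxes, each with slack at most $t$ for some $\theta\ge1/2$. Let $T$ be the restriction of $E+E'$ to the common edges. Every subset $Y$ of $T$ satisfies $\mathrm{cost}_E(Y)=-\mathrm{cost}_{E'}(Y)$.

A cycle in $T$ would lower one of $E,E'$, either in size or by the tie-breaking rule. Hence $T$ is a forest. Its degrees are even at vertices interior to both boxes, so every vertex of $T$ is joined to a rim by a path $\pi\subset T$. Adding the two slack inequalities for $\pi$ gives $0\ge2\theta\,\mathrm{span}(\pi)-2t$. Thus $E$ and $E'$ agree on all edges at any common vertex farther than $2t$ from both rims.

**Proof of Lemma 6.** Choose a reduced minimizer $E_z$ in each of the $81$ boxes, and call $\Lambda_{L/2}(z)$ its core. Since $2\kappa L<L/2$, these explanations agree wherever their cores overlap. Every vertex of $\Lambda_{2L}(v)$ is within $L/4$ of some $z$, so it lies in a core together with its four edges. The $E_z$ therefore define a single explanation $E$ in $\Lambda_{2L}(v)$.

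Cut a path $\pi$ whenever it first reaches distance $L/4$ from the previous cut, starting from one end. This produces $n$ pieces of span $L/4$ and one last piece. Each piece $\pi_i$ lies in a core, so

$$\mathrm{cost}_E(\pi)\ge\theta\sum_i\mathrm{span}(\pi_i)-(n+1)\kappa L\ge(\theta-4\kappa)\,\mathrm{span}(\pi)-\kappa L.\qquad∎$$

**Proof of Lemma 7.** For each of the three boxes, let $E_z$ be a reduced minimizer of the slack and $E_z^*$ the least explanation. Both are reduced, so $E_z+E_z^*$ is a forest with even interior degrees. It splits into edge-disjoint paths with both ends on the rim.

For such a path $\pi$, the set $E_z^*+\pi$ is an explanation. Hence $\mathrm{cost}_{E_z^*}(\pi)\ge0$, and so $\mathrm{cost}_{E_z}(\pi)\le0$. If $\pi$ passed through $v$, cutting it there would give

$$\mathrm{cost}_{E_z}(\pi)\ge2\Big(\frac{L-1}2-\frac L8\Big)>0,$$

a contradiction. So $E_z^*=E_z$ on the four edges at $v$. The three $E_z$ agree on these edges because $L-1>L/4$. The layer therefore acts there as $E_v$ does, and $\partial E_v=s$ at $v$. ∎

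### Proof of Theorem 1

Put $\epsilon=c_0\gamma/\log^2(1/\gamma)$. We choose $c_0$ small in terms of $R$, and then assume $\gamma\le\gamma_0$ for a sufficiently small $\gamma_0$. For larger $\gamma$, Eq. (1) also holds with gap $\gamma_0J$, so that case follows by adjusting $c_0$ and $C_0$.

**Step 1: the slack stays small under doubling.** A move at $x$ changes $s^\flat$ by the boundary of $O(1)$ edges near $x$. Suppose that $s$ has no anyon in $\Lambda_{3R}(x)$. Then $\partial F$ is empty or forms a separate component of even size and diameter at most $2R$, so the move leaves $s^\flat$ unchanged.

Take $\Phi(s)=\sigma^\theta_\Lambda(s^\flat)$, for which $\lambda=O(1)$. Every $s\in S_{x,F}$ then has an anyon in $\Lambda_{3R}(x)$, and $x$ lies within $O(1)$ of $\Lambda$. Let $N$ count the anyons of $s$ in a box $\Lambda^+$ obtained by enlarging $\Lambda$ by a sufficiently large constant. If $\Pr(\Phi\le u)\ge1/2$, Lemma 5 gives

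$$\Pr(\Phi\ge u+\tau)\le\frac{C_1}{\gamma\tau^2}\,\mathbb E\big[N\,\mathbf 1_{\Phi>u-\lambda}\big],\tag{4}$$

where $C_1$ depends only on $R$. Set

$$m=\lceil3\log_2(1/\gamma)\rceil,\qquad\kappa=\frac1{8m},\qquad L_j=4\cdot2^j,\qquad\theta_j=1-4\kappa j .$$

We claim that for all $v$ and $0\le j\le m$,

$$\Pr\Big(\sigma^{\theta_j}_{\Lambda_{L_j}(v)}(s^\flat)>\kappa L_j\Big)\le\frac1{162}.\tag{5}$$

For $j=0$, the box contains an anyon with probability at most $81\epsilon$, and an empty box has zero slack.

Assume (5) for $j$, and let $\Phi$ be the slack at level $j+1$. Lemma 6 and a union bound give $\Pr(\Phi\le\kappa L_j)\ge1/2$. Apply (4) with $u=\tau=\kappa L_j$ and $\mathbb EN\le C\epsilon L_j^2$. This yields

$$\Pr(\Phi\ge\kappa L_{j+1})\le\frac{C\epsilon}{\gamma\kappa^2}\le Cc_0 ,$$

which is at most $1/162$ for small $c_0$. This proves (5).

**Step 2: one matching layer rarely fails.** Let $L=L_m$, so that $4\gamma^{-3}\le L\le8\gamma^{-3}$ and $\theta_m=1/2$. Let $\Lambda=\Lambda_L(v)$ and $n_0=4\epsilon|\Lambda^+|$.

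We first bound $N$. Markov's inequality gives $\Pr(N\le n_0/2)\ge1/2$. At most $CL^2$ moves can change $N$, each by $O(1)$. Lemma 5 therefore gives the hypothesis of (3) with $b=0$ and $\tau=CL/\sqrt\gamma$. Since $n_0/\tau\ge c\epsilon L\sqrt\gamma\ge cc_0\gamma^{-3/2}/\log^2(1/\gamma)$, for small $\gamma$ we obtain

$$\Pr(N>n_0)\le2^{-1/\gamma}.$$

Now take $\Phi=\sigma^{1/2}_\Lambda(s^\flat)$. In (4), use

$$\mathbb E\big[N\,\mathbf 1_{\Phi>u-\lambda}\big]\le n_0\,G(u-\lambda)+|\Lambda^+|\,2^{-1/\gamma},$$

and choose $\tau^2=2C_1n_0/\gamma$. Then $\lambda\le\tau\le C\sqrt{c_0}\,L/\log(1/\gamma)$. By (5), we can apply (3) with $a=L/16$, $b=2^{-1/\gamma}/(8\epsilon)$ and $n=\lfloor L/(32\tau)\rfloor$. The result is

$$\Pr(\Phi>L/8)\le2\gamma^{c/\sqrt{c_0}}+\frac{2^{-1/\gamma}}{4\epsilon}\le\tfrac13\gamma^{40000},$$

provided $c_0$ and then $\gamma_0$ are small enough.

Cleaning followed by matching with radius $L$ is a decoder of range at most $D_1=2L$, where $1/\gamma\le D_1\le\gamma^{-4}$. By Lemma 7, it leaves an anyon at any given vertex with probability at most $D_1^{-10^4}$.

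**Step 3: iteration.** Suppose a decoder has range $D_k\ge1/\gamma$, and its residual syndrome $\tilde s$ satisfies $\Pr(\tilde s_v=1)\le D_k^{-10^4}$ for all $v$. Fix an integer $D$ with $D_k^{65}\le D\le D_k^{65^2}$, and put $L=\lfloor D/2\rfloor\ge D_k^{64}$.

Take $\Phi(s)=W_\Lambda(\tilde s)$ for a box $\Lambda$ of radius $L$. A union bound gives $\Pr(\Phi=0)\ge1/2$. A move at $x$ changes $\tilde s$ by the boundary of an edge set in $\Lambda_{2D_k}(x)$. We may therefore take $\lambda=CD_k^2$, and at most $CL^2$ moves affect $\Phi$.

Assume $u+\tau+\lambda\le L$, and define two events:

- $\mathcal E$ is the event $u-\lambda<\Phi<u+\tau+\lambda$.
- $\mathcal Y_x$ is the event that $\tilde s$ has an anyon in the interior of $\Lambda$ within distance $2D_k$ of $x$.

If a move at $x$ changes $\Phi$, then $\mathcal Y_x$ holds before or after it. The symmetry of $\nu_F$ under the move and Cauchy–Schwarz give

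$$\nu_F(S_{x,F})\le2\,\nu_F(S_{x,F}\cap\mathcal Y_x)\le2\sqrt{\Pr(\mathcal E\cap\mathcal Y_x)\Pr(\mathcal E)} .$$

On $\mathcal E$, the interior contains at most $2\Phi\le2L$ anyons of $\tilde s$. Hence $\sum_x\Pr(\mathcal E\cap\mathcal Y_x)\le CD_k^2L\Pr(\mathcal E)$. Applying Cauchy–Schwarz to the sum over moves yields

$$\sum_{x,F}\nu_F(S_{x,F})\le CD_kL^{3/2}\Pr(\mathcal E).$$

Since $1/\gamma\le D_k$, Lemma 5 now gives

$$G(u+\tau)\le\frac{CD_k^6L^{3/2}}{\tau^2}\,G(u-\lambda).$$

Choose $\tau$ to be a large constant times $D_k^3L^{3/4}$, and apply (3) with $a=b=0$. As $L^{1/4}D_k^{-3}\ge L^{13/64}$ and $13/64>1/5$, for small $\gamma_0$ we find

$$\Pr(\Phi>L/16)\le2^{-\lfloor cL^{13/64}\rfloor}\le\tfrac13e^{-D^{1/5}} .$$

Now add a matching layer of radius $L$. The composite decoder has range at most $D$. By $\sigma\le2W$ and Lemma 7, it leaves an anyon at any given vertex with probability at most $e^{-D^{1/5}}$, which is below $D^{-10^4}$.

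Taking $D=D_{k+1}=D_k^{65}$ continues the induction. The intervals $[D_k^{65},D_k^{65^2}]$ cover all $D\ge D_1^{65}$, and the number of layers is $O(\log\log D)$. ∎

### Proof of Theorem 2

**(a)** Copy all stabilizer values into ancillas. Apply the $Z$ corrections controlled on the ancillas, and then the $X$ corrections. Each of these three rounds consists of commuting gates of diameter $O(D)$, so the resulting unitary $U$ has light cone $O(D)$.

By Theorem 1, all stabilizers in a square slightly larger than $Q$ then hold with probability at least $1-\delta$. Projecting onto this event changes the state by at most $\sqrt\delta$ in trace distance. Every Pauli operator on $Q$ either anticommutes with one of these stabilizers or is, up to a phase, a product of them. The projected state therefore equals the toric code on $Q$.

**(b)** We use Bravyi's braiding argument, as described in Ref. [16] and made quantitative in Ref. [17]. Let $P$ project onto satisfying all stabilizers in the central square of side $\ell/2$.

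We may assume that $\ell/(t+D)$ exceeds a large constant, since otherwise the bound is trivial. Then $U^\dagger PU$ is supported in $Q$, and its expectation in $\rho$ is at least $1-\delta$. By linearity, it remains to bound its expectation in $V|0\rangle$, where $|0\rangle$ is a product state and $V$ has light cone $t$.

Conjugate all code operators by $UV$, which thickens their supports by $O(t+D)$. Place $\lfloor c\ell/(t+D)\rfloor^2$ well-separated squares in the central square, each of side a large constant times $t+D$. Their conjugated projectors $P_i$ have disjoint supports, so

$$\langle0|P|0\rangle\le\prod_i\langle0|P_i|0\rangle .$$

We show that $\eta=1-\langle0|P_i|0\rangle$ is at least $1/16$.

In square $i$, take a $Z$ loop $\Gamma$ and an $X$ loop that crosses it twice. Split the $X$ loop into arcs $M_1,M_2$ at two points far from $\Gamma$, one inside and one outside. Each arc anticommutes with $\Gamma$, and the geometry can be chosen so that no site belongs to all three thickened supports. Both loops act as the identity on the range of $P_i$, so

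$$\|(\Gamma-1)|0\rangle\|\le2\sqrt\eta,\qquad\|(M_1-M_2)|0\rangle\|\le2\sqrt\eta .$$

Split the support of $\Gamma$ into two parts, with part $j$ disjoint from the support of $M_j$. Let $\Pi_j$ project part $j$ onto its product state, and put $\Pi=\Pi_1\Pi_2$. Then

$$\|(1-\Pi)M_1|0\rangle\|=\|(1-\Pi_2)(M_1-M_2)|0\rangle\|\le2\sqrt\eta,$$

$$\|(\Gamma-1)\Pi\|=\|(\Gamma-1)|0\rangle\|\le2\sqrt\eta .$$

Together these give $\|(\Gamma-1)M_1|0\rangle\|\le6\sqrt\eta$. By anticommutation, the same norm equals $\|(\Gamma+1)|0\rangle\|\ge2-2\sqrt\eta$. Hence $\eta\ge1/16$. ∎

### Proof of Corollary 3

Take a frame of spacing $a\le r$ that acts within distance $r$, with violation probabilities at most $\epsilon$. Let $r$ exceed the interaction range, and put $b=\lceil r/a\rceil$.

Define a coarse frame by multiplying $b$ operators $Z_e$ along each coarse edge and $b$ operators $X_e$ across each coarse dual edge. Each coarse stabilizer is a product of $b^2$ original ones, so it is violated with probability $O(r^2\epsilon)$. The coarse frame has $R=O(1)$ and $J=O(r^2)$. It thus satisfies (2) whenever $\epsilon<c\,r^{-4}\log^{-2}r$, with $c$ depending on the gap and the interaction.

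Consequently, if case 1 fails for this $c$, some frame satisfies (2). If any frame satisfies (2), conjugate it by the unitary $U$ of Theorem 2. This gives frames that act within distance $O(D)$ and have violation probability at most $e^{-D^{1/5}}$, which is case 2. The two cases are incompatible. ∎

### Proof of Theorem 4

**Construction and part (a).** Introduce a qubit on each vertex, with Pauli operators $\hat X_v,\hat Z_v$. The Kramers–Wannier homomorphism $\mathcal K$ sends $A_v$ to $\hat Z_v$ and $Z_{vw}$ to $\hat X_v\hat X_w$. Its domain consists of all local operators that commute with every $B_p$. Define

$$|\pm\rangle_\epsilon=\sqrt{1-\epsilon}\,|0\rangle\pm\sqrt\epsilon\,|1\rangle .$$

Let $\hat k_{vw}$ project onto the orthogonal complement of $\mathrm{span}\{|{+}{+}\rangle_\epsilon,|{-}{-}\rangle_\epsilon\}$. It commutes with $\hat Z_v\hat Z_w$, so it is the image under $\mathcal K$ of a projector $k_{vw}$ generated by $A_v,A_w,Z_{vw}$. Set

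$$H_\epsilon=\sum_ek_e+\sum_p\frac{1-B_p}2,\qquad\omega_\epsilon(O)=\langle\Omega|\mathcal K(O_\emptyset)|\Omega\rangle,\qquad|\Omega\rangle=\bigotimes_v|+\rangle_\epsilon .$$

Here $O=\sum_\phi O_\phi$ is the decomposition according to the set $\phi$ of plaquette operators with which each part anticommutes.

Every term of $H_\epsilon$ has zero expectation, and (a) holds by construction. At $\epsilon=1/2$ we have $k_e=(1-Z_e)/2$, so the ground state is a product state with gap at least $1$. Assume from now on that $\epsilon<1/2$.

**Part (b).** The parts $O_\phi$ have no cross terms in (1), and each part with $\phi\ne\emptyset$ costs energy at least $1$. It suffices to treat the vector $\mathcal K(O_\emptyset)|\Omega\rangle$.

Call $|-\rangle_\epsilon$ empty and its orthogonal state occupied. In $|\Omega\rangle$, the occupations $\eta_v$ are independent with mean $q=4\epsilon(1-\epsilon)$. Our vector equals $f(\eta)|\Omega\rangle$ for a local complex function $f$.

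The kernel of $\hat k_{vw}$ consists of functions that take the same value on the three non-empty states of the edge. Computing the squared distance to this kernel shows that the energy is at least $\frac{1-q}4\mathcal D(f)$, where

$$\mathcal D(f)=\sum_{(z,z')}\mathbb E\big[\eta_z\,|f(\eta^{z\to z'})-f(\eta)|^2\big].$$

The sum is over ordered neighbors, and $\eta^{z\to z'}$ is obtained by emptying $z$ and making $z'$ occupied.

Up to constants, this is the Dirichlet form of the coalescing and branching exclusion process, whose relaxation on finite graphs is analyzed in Ref. [18]. We give a direct infinite-volume bound by the path method used for kinetically constrained models [19].

Let $y$ be the occupied site nearest to $x$ in $\ell^1$ distance within the closed upper-right quadrant of $x$, excluding $x$ itself. Break ties lexicographically, and let $r_x$ be the distance. Since $\Pr(r_x\ge r)\le(1-q)^{r(r+1)/2-1}$, we have $\mathbb E\,e^{qr_x^2/4}\le C$.

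Let $\nabla_xf$ be the change in $f$ when $\eta_x$ is flipped, and let $\mathbb E_{>x}$ average over lexicographically later sites. The martingale decomposition and Cauchy–Schwarz give

$$\mathrm{Var}(f)=q(1-q)\sum_x\mathbb E\,|\mathbb E_{>x}\nabla_xf|^2\le C(1-q)\sum_x\mathbb E\big[\eta_x\,e^{-qr_x^2/4}\,|\nabla_xf|^2\big].$$

To empty $x$, walk its particle to $y$, where it merges. With $r=r_x$ and $\alpha=(y_1-x_1)/r$, use the sites

$$z_i=y-\big(\lfloor i\alpha\rfloor,\ i-\lfloor i\alpha\rfloor\big),\qquad i=r,r-1,\dots,0 .$$

The intermediate sites are empty. If $\delta_if$ is the change in $f$ on leaving $z_i$, then

$$|\nabla_xf|^2\le(1+\log r)\sum_{i=1}^ri\,|\delta_if|^2 .$$

The configuration just before step $i$ arises from $\eta$ by exchanging the occupations of $x$ and $z_i$, which preserves the measure. In that configuration, $y$ is the nearest occupied site in the quadrant of $z_i$. So the configuration and $z_i$ determine $y$ and $i$. For each $r\ge i$, at most $2r/i$ starting points $x$ are compatible with these data. Therefore

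$$\mathrm{Var}(f)\le C(1-q)\,\mathcal D(f)\sum_{r\ge1}r(1+\log r)\,e^{-qr^2/4}\le C(1-q)\,\frac{\log(2/q)}q\,\mathcal D(f).$$

Since $2\epsilon\le q\le4\epsilon$, the gap is at least $c\epsilon/\log(1/\epsilon)$. The path of Hamiltonians from $\epsilon$ to $1/2$ is thus uniformly gapped.

**Part (c).** The parity of the residual syndrome in $\Lambda_{3D}(v)$ is the parity of $s$ in that box plus the parity of $K(s)$ on the edges leaving it. The second term does not depend on $s$ in $\Lambda_D(v)$.

That smaller box contains at least $1/\epsilon$ independent bits, so its parity takes each value with probability at least $(1-e^{-2})/2$. The residual syndrome in $\Lambda_{3D}(v)$ is therefore non-empty with at least this probability. A union bound over its $(6D+1)^2$ vertices completes the proof. ∎
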